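\documentclass{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ham}{\Ham(M,\omega)}
\newcommand{\symp}{\Symp(M,\omega)}
\newcommand{\gen}[1]{\overline{\langle #1\rangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Abstract compact subgroups of $\Ham(M,\omega)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Hofer metric to determine which compact groups can act effectively
by Hamiltonian diffeomorphisms on a closed symplectic manifold, when the
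action is not assumed to be continuous. They are exactly the compact groups
which are abstractly isomorphic to subgroups of unitary groups. The main step
is that a profinite group with such an action is virtually abelian. As an
application we show that $SO(3,\mathbb{Q}_p)$ has no effective symplectic
action on any closed symplectic manifold, which answers a question of
Polterovich.
\end{abstract}
\maketitle

\section{Introduction}
A compact group acting continuously and effectively by diffeomorphisms of a
closed manifold is a Lie group, by the theorem of Bochner and Montgomery
\cite{BM}. Without continuity this is far from true. The field $\mathbb{Q}_p$
embeds in $\mathbb{C}$, and so $p$-adic matrix groups act on complex
projective spaces. For Hamiltonian actions the abelian examples survive: the
group $\mathbb{Z}_p$ is abstractly a subgroup of $\mathbb{R}$, and so of any
non-periodic Hamiltonian flow.

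Polterovich \cite{Papp} showed that compact semisimple $p$-adic Lie groups
cannot act effectively by Hamiltonian diffeomorphisms on closed symplectically
aspherical manifolds. His argument uses Shelukhin's Floer theoretic work
\cite{S} on the symplectic Hilbert--Smith conjecture. He left open whether
$SO(3,\mathbb{Q}_p)$ can act effectively on some closed symplectic manifold.
Earlier obstructions to abstract actions, based on torsion and distortion, also
restrict the manifold, see \cite{P, AS}. In this paper we treat all closed
symplectic manifolds and all compact groups.

Throughout, $(M,\omega)$ is a closed connected symplectic manifold,
diffeomorphisms are $C^\infty$, and compact groups are Hausdorff.
\emph{Homomorphisms into diffeomorphism groups are never assumed to be
continuous or measurable.}

\subsection{Profinite groups and $\ham$}
A group is \emph{virtually abelian} if it has an abelian subgroup of finite
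index. For a compact group this subgroup can be taken open and normal. Our main
result is proved in Section \ref{section.profinite}.

\begin{theorem}\label{theorem.main}
A profinite group which admits an injective homomorphism to $\ham$ is virtually
abelian.
\end{theorem}

A totally disconnected locally compact group has an open profinite subgroup, by
van Dantzig's theorem. So we get:

\begin{corollary}
A totally disconnected locally compact group which admits an injective
homomorphism to $\ham$ has an open abelian subgroup.
\end{corollary}

This excludes, for example, non-abelian free pro-$p$ groups, the absolute
Galois group of $\mathbb{Q}$, the automorphism group of the trivalent tree, and
all open subgroups of $SL(n,k)$, for $n\geq 2$ and $k$ a non-archimedean local
field of any characteristic.

\subsection{Hofer norm and ``small subgroups''}
For $X\subset\ham$ let $\|X\|$ denote the supremum of the Hofer norms of its
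elements, (see \eqref{eq.hofer}). The geometric part of the proof is the
following descending chain condition, proved in Section \ref{section.hofer}.

\begin{theorem}\label{theorem.chain}
Let $G$ be a compact group and $\rho:G\to\ham$ a homomorphism. If
$H_1\supset H_2\supset\cdots$ are closed subgroups of $G$ with
$\|\rho(H_j)\|\to0$, then $\rho(H_j)$ is trivial for all large $j$.
\end{theorem}

To produce such chains we use two observations. A compact group acting on $M$
has many elements of small Hofer norm, by separability. And if $x$ has small
norm then so does every commutator $[x,g]$, however complicated $g$ may be.
Theorem \ref{theorem.main} comes from assembling these commutators into closed
subgroups.

Pulling back the Hofer norm to a compact group is the approach of \cite{Papp},
see also \cite{PSS}. The use of commutators goes back to van der Waerden
\cite{W}, and it is combined with separability of a bi-invariant metric by
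Dowerk and Thom \cite{DT}. The proof of Theorem \ref{theorem.chain} is a
diagonal argument in the tradition of Chase \cite{C} and Dudley \cite{D}. We
also use theorems of Mundet i Riera, Nikolov--Segal and Zelmanov, stated in
Section \ref{section.prelims}. Through them Theorem \ref{theorem.main} depends
on the classification of finite simple groups.

\subsection{Generalizations to compact groups and to $\symp$}
For general compact groups there is a complete answer.

\begin{theorem}\label{theorem.compact}
Let $G$ be a compact group.
\begin{enumerate}
\item Let $G\to\ham$ be an injective homomorphism. Then $G$ has an open
subgroup $SA$, where $S$ and $A$ are commuting closed subgroups, $A$ is
abelian, and $S$ is a connected semisimple Lie group (possibly trivial).
Moreover the action $S\times M\to M$ is smooth.
\item The group $G$ embeds in $\ham$ for some $(M,\omega)$ if and only if it is
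abstractly isomorphic to a subgroup of $U(N)$ for some $N$.
\end{enumerate}
\end{theorem}

For symplectic actions which are not Hamiltonian one more commutator is needed.
Recall that a group is \emph{metabelian} if its commutator subgroup is abelian.

\begin{theorem}\label{theorem.symp}
A topologically finitely generated pro-$p$ group which admits an injective
homomorphism to $\symp$ has an open metabelian subgroup.
\end{theorem}

Here ``metabelian'' cannot be replaced by ``abelian'' or even by ``nilpotent'',
already for $M=T^2$, see Remark \ref{remark.sharp}.

\subsection{A special case: $SO(3,\mathbb{Q}_p)$}
The following is proved in Section \ref{section.lie}, along with the previous
two theorems. Its last assertion answers Polterovich's question.

\begin{theorem}\label{theorem.padic}
Let $G$ be a $p$-adic Lie group with simple Lie algebra. Then every
homomorphism $G\to\symp$ has open kernel. In particular, for every prime $p$,
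the group $SO(3,\mathbb{Q}_p)$ has no effective action by symplectomorphisms on
$(M,\omega)$.
\end{theorem}

Both the symplectic form and compactness of $M$ are needed. As a subgroup of
$SO(3,\mathbb{C})\simeq PSL(2,\mathbb{C})$, the group $SO(3,\mathbb{Q}_p)$ acts
effectively by Hamiltonian diffeomorphisms on $T^*S^2$. It also acts
effectively by volume preserving diffeomorphisms on the quotient of
$PSL(2,\mathbb{C})$ by a cocompact lattice.

Our proof uses smoothness of the individual maps in an essential way, and it
leaves the following open.

\begin{question}
Does Theorem \ref{theorem.main} hold for the $C^0$ closure of $\ham$ in the
homeomorphism group of $M$?
\end{question}

\section{Preliminaries}\label{section.prelims}
We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. For a compact group $K$ we
denote by $K'$ the closure of the commutator subgroup, by $K^0$ the identity
component, and by $C_K(A)$ the centralizer of a subset $A$.

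\subsection{The Hofer metric}
Let $\phi_F$ be the time one map of the Hamiltonian flow of a smooth function
$F:[0,1]\times M\to\mathbb{R}$. The Hofer norm \cite{H} on $\ham$ is
\begin{equation}\label{eq.hofer}
\|\phi\|=\inf_{\phi_F=\phi}\int_0^1(\max F_t-\min F_t)\,dt.
\end{equation}
It is subadditive, and invariant under inversion and conjugation. Hence
\begin{equation}\label{eq.commutator}
\|[x,g]\|=\|[g,x]\|\leq2\|x\|\qquad\text{for all }x,g\in\ham.
\end{equation}
Fix an embedding $M\subset\mathbb{R}^N$ and give $M$ the induced Riemannian
metric. The energy-capacity inequality of Lalonde and McDuff \cite{LM},
together with compactness of $M$, gives:

\begin{theorem}\label{theorem.LM}
For every $r>0$ there is $c(r)>0$ such that $\|\phi\|\geq c(r)$ whenever
$\phi(B)\cap B=\emptyset$ for some open ball $B\subset M$ of radius $r$.
\end{theorem}

Let $\tau$ be the topology on $\ham$ generated by the $C^\infty$ topology and
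the Hofer metric. It is a metrizable group topology. It is separable, since
$F\mapsto\phi_F$ is a $\tau$-continuous surjection from the separable space
$C^\infty([0,1]\times M)$. Subspaces of separable metrizable spaces are
separable, so we have:

\begin{lemma}\label{lemma.cover}
If $H$ is any subgroup of $\ham$ and $V$ is a $\tau$-neighborhood of the
identity, then $H$ is covered by countably many left translates of $H\cap V$.
\end{lemma}

We need two facts about finite subgroups. The first is due to Mundet i Riera
\cite{Mu}, and the second to Mann and Su \cite{MSu}.

\begin{theorem}\label{theorem.jordan}
There are integers $J,d\geq1$, depending only on $(M,\omega)$, such that:
\begin{enumerate}
\item every finite subgroup of $\ham$ has a normal abelian subgroup of index at
most $J$;
\item for no prime $p$ does $\ham$ contain $(\mathbb{Z}/p)^{d+1}$.
\end{enumerate}
\end{theorem}

\subsection{Commutators and compact groups}
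\begin{theorem}[Nikolov--Segal \cite{NS}]\label{theorem.NS}
For each $r$ there is $f(r)$ with the following property. If a profinite group
$K$ is topologically generated by $x_1,\ldots,x_r$, then every element of $K'$
is a product of $f(r)$ commutators of the form $[g,x_i^{\pm1}]$ with $g\in K$.
\end{theorem}

For finite groups this is \cite[Theorem 1.2]{NS}, with the normal subgroup
taken to be the whole group. The profinite case follows because the set of such
products is compact.

\begin{theorem}[Zelmanov \cite{Z}]\label{theorem.Z}
Every infinite compact group contains an infinite abelian subgroup.
\end{theorem}

For Lie groups we use van der Waerden's observation \cite{W}.

\begin{lemma}\label{lemma.W}
Let $G$ be a real or $p$-adic Lie group with simple Lie algebra $\mathfrak g$
of dimension $k$, and let $x\in G$ satisfy $\Ad(x)\neq1$. Then there are
conjugates $x_1,\ldots,x_k$ of $x$ such that the products
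$[x_1,h_1]\cdots[x_k,h_k]$, $h_i\in G$, cover a neighborhood of $1$.
\end{lemma}
\begin{proof}
The differential of $h\mapsto[y,h]$ at $1$ is $1-\Ad(y^{-1})$. As $y$ runs over
the conjugates of $x$, the images of these maps span a non-zero
$\Ad$-invariant subspace. This is an ideal, so it is $\mathfrak g$. Hence $k$
of the images span, and the corresponding product map is a submersion at the
identity.
\end{proof}

\section{Hofer geometry and compact groups}\label{section.hofer}
We first compare the Hofer norm with the size of derivatives. The next lemma is
classical, cf. \cite{BM}.

\begin{lemma}\label{lemma.nss}
Some $C^1$ neighborhood of the identity in $\Diff(M)$ contains no non-trivial
subgroup. Consequently, for each $m\geq1$, some $C^1$ neighborhood of the
identity contains no $\phi\neq1$ with $\phi^m=1$.
\end{lemma}
\begin{proof}
Consider those $\phi$ for which $u(x)=\phi(x)-x\in\mathbb{R}^N$ is
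$\frac12$-Lipschitz with respect to the Euclidean distance. They form a $C^1$
neighborhood of the identity, and satisfy
\[
|\phi^2(x)-x|=|u(\phi(x))+u(x)|\geq\tfrac32|\phi(x)-x|.
\]
If all powers of $\phi$ lie in this neighborhood we may iterate the inequality,
and since $M$ is bounded we get $\phi=1$.
\end{proof}

Let $\mathcal B_R$ be the set of $\phi\in\ham$ such that
$|(\phi\circ\gamma)''|\leq R$ for every unit speed geodesic
$\gamma:\mathbb{R}\to M$, with derivatives taken in $\mathbb{R}^N$. Every
element of $\ham$ lies in $\mathcal B_R$ for some $R\in\mathbb{N}$.

\begin{lemma}\label{lemma.bounded}
The sets $\mathcal B_R$ have the following properties.
\begin{enumerate}
\item For each $\psi\in\ham$ and each $R$ there is $R'$ with
$\psi\mathcal B_R\subset\mathcal B_{R'}$.
\item If $\phi_j\in\mathcal B_R$ and $\|\phi_j\|\to0$, then $\phi_j\to1$ in
$C^1$.
\item $\mathcal B_R$ is closed in $\ham$ for the Hofer metric.
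\end{enumerate}
\end{lemma}
\begin{proof}
We use Landau's inequality for a map $v:\mathbb{R}\to\mathbb{R}^N$:
\begin{equation}\label{eq.landau}
\sup|v'|^2\leq4\sup|v|\cdot\sup|v''|.
\end{equation}
Since $M$ is bounded, it gives a common Lipschitz constant $L$ for the elements
of $\mathcal B_R$. Now (1) follows from the chain rule.

If $\phi\in\mathcal B_R$ moves a point $x$ by a distance at least $\delta$,
then it displaces the open ball of radius $\delta/(L+1)$ about $x$. So in (2),
Theorem \ref{theorem.LM} gives $\phi_j\to1$ uniformly. Applying
\eqref{eq.landau} to $\phi_j\circ\gamma-\gamma$ we get convergence in $C^1$.

For (3), let $\phi_j\in\mathcal B_R$ converge to $\phi$ in the Hofer metric. By
(1) and (2), $\phi^{-1}\phi_j\to1$ uniformly, so $\phi_j\to\phi$ uniformly. The
inequalities
\[
|\phi_j(\gamma(t))+\phi_j(\gamma(-t))-2\phi_j(\gamma(0))|\leq Rt^2
\]
pass to the limit, and letting $t\to0$ shows that $\phi\in\mathcal B_R$.
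\end{proof}

\subsection{Proof of Theorem \ref{theorem.chain}}
We claim that $\rho(H_j)\subset\mathcal B_R$ for some $j$ and $R$. Suppose not.
By Lemma \ref{lemma.bounded}(1), no left coset of any $H_j$ is then mapped into
any $\mathcal B_R$. We construct left cosets
$C_0\supset C_1\supset\cdots$ of subgroups in the chain, with
\[
\rho(C_R)\cap\mathcal B_R=\emptyset\qquad\text{for }R\geq1.
\]
Take $C_0=H_1$. Given $C_{R-1}$, choose $g\in C_{R-1}$ with
$\rho(g)\notin\mathcal B_R$. By Lemma \ref{lemma.bounded}(3) the Hofer distance
from $\rho(g)$ to $\mathcal B_R$ is positive. So for large $j$ the coset
$C_R=gH_j$ is contained in $C_{R-1}$ and has the required property.

The sets $C_R$ are compact, non-empty and nested, so they have a common point.
Its image under $\rho$ lies in no $\mathcal B_R$, which is impossible. This
proves the claim.

By the claim and Lemma \ref{lemma.bounded}(2), any given $C^1$ neighborhood of
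the identity contains $\rho(H_j)$ for large $j$. Lemma \ref{lemma.nss} finishes
the proof. \qed

\subsection{Elements of small norm}
From now on a \emph{compact subgroup} of $\ham$ means a subgroup equipped with
some compact group topology, and similarly for \emph{profinite subgroup}. This
topology need not be related to $\tau$. Unless stated otherwise, the words
open, closed and meager refer to the compact topology.

\begin{lemma}\label{lemma.baire}
Let $K$ be a compact subgroup of $\ham$ and $V$ a $\tau$-neighborhood of the
identity.
\begin{enumerate}
\item The image of $K\cap V$ in the quotient of $K$ by any closed normal
subgroup is non-meager. Also $(K\cap V)\times(K\cap V)$ is non-meager in
$K\times K$.
\item The closure of $K\cap V$ is a neighborhood of $1$ in $K$.
\item If $K$ has finite exponent then $K$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lemma.cover}, countably many translates of each set in (1) cover
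the corresponding compact group. So (1) follows from Baire's theorem. For (2),
choose a $\tau$-neighborhood $V_0$ of the identity with $V_0^{-1}V_0\subset V$.
The closure $X$ of $K\cap V_0$ has interior by (1), and $X^{-1}X$ is contained
in the closure of $K\cap V$. For (3), Lemma \ref{lemma.nss} gives $V$ with
$K\cap V=\{1\}$, so $K$ is discrete by (2).
\end{proof}

\subsection{Abelian normal subgroups}
\begin{proposition}\label{prop.abelian}
Let $K$ be a compact subgroup of $\ham$ and $A$ a closed abelian normal
subgroup of $K$. Then $C_K(A)$ is open.
\end{proposition}
\begin{proof}
The group $E=K/C_K(A)$ acts faithfully on $A$. It is profinite, because $K^0$
acts trivially on the discrete dual group of $A$. Suppose that $E$ is infinite.
By Theorem \ref{theorem.Z} it has an infinite closed abelian subgroup.
Replacing $K$ by the preimage of this subgroup, we may assume that $E$ is
infinite and abelian.

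Write $A$ additively. If $B\subset A$ is a closed $E$-invariant subgroup and
$a\in E$, then $(a-1)B$ is a closed $E$-invariant subgroup of $B$. Its elements
are commutators, so \eqref{eq.commutator} gives
\begin{equation}\label{eq.module}
\|(a-1)B\|\leq2\|x\|\qquad\text{for every lift }x\in K\text{ of }a.
\end{equation}
In each of two cases we construct a chain contradicting Theorem
\ref{theorem.chain}.

\emph{Case 1: $E$ has an element $a_0$ of infinite order.} An infinite
procyclic group has only countably many elements of finite order, so these form
a meager set. Applying Lemma \ref{lemma.baire}(1) to the preimage of
$\gen{a_{j-1}}$ in $K$, we choose inductively $a_j\in\gen{a_{j-1}}$ of infinite
order, with a lift of norm less than $1/j$. Set $B_j=(a_j-1)A$. The group
$\gen{a_{j-1}}$ acts trivially on $A/B_{j-1}$, so $B_j\subset B_{j-1}$. We have
$\|B_j\|\to0$ by \eqref{eq.module}, while $B_j\neq0$ because the action is
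faithful.

\emph{Case 2: $E$ is a torsion group.} By Baire's theorem the compact abelian
group $E$ has finite exponent $e$. Its dual is then a direct sum of finite
cyclic groups, so $E$ is an infinite product of finite cyclic groups. Passing
to a countably infinite subproduct, we may assume that $E$ has only countably
many open subgroups.

Call a closed invariant subgroup $B\subset A$ \emph{large} if no open subgroup
of $E$ acts trivially on it. Thus $A$ is large, and large subgroups are
non-zero. We claim that if $B$ is large, then $(a-1)B$ is large for all $a$
outside a meager set.

The exceptional set is the union, over the open subgroups $E_0\subset E$, of
the sets
\[
X(E_0)=\{a\in E\mid(a-1)(b-1)B=0\text{ for all }b\in E_0\}.
\]
Each $X(E_0)$ is a closed subgroup, so it is enough to show that none is open.
Suppose that $E_1=X(E_0)\cap E_0$ is open. For $c\in E_1$ we have
$(c-1)^2B=0$, and therefore
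\[
e(c-1)B=(c^e-1)B=0.
\]
So $(c-1)B$ lies in $F=\{v\in A\mid ev=0\}$, which is finite by Lemma
\ref{lemma.baire}(3). Choose a neighborhood $O$ of $0$ in $A$ with
$O\cap F=\{0\}$. By compactness of $B$ we have $(c-1)B\subset O$ for all $c$ in
some open subgroup of $E_1$. This subgroup acts trivially on $B$, a
contradiction. The claim is proved.

By the claim and Lemma \ref{lemma.baire}(1) we can choose inductively large
subgroups $B_0=A$ and $B_j=(a_j-1)B_{j-1}$, where $a_j$ has a lift of norm less
than $1/j$. By \eqref{eq.module} this again contradicts Theorem
\ref{theorem.chain}.
\end{proof}

\begin{corollary}\label{corollary.derived}
Let $K$ be a profinite subgroup of $\ham$. If $K'$ is virtually abelian then so
is $K$.
\end{corollary}
\begin{proof}
Choose an open normal subgroup $U_0\subset K$ with $U_0\cap K'$ abelian. By
Proposition \ref{prop.abelian} the group $U=C_{U_0}(U_0\cap K')$ is open. The
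commutators of $U$ are central in $U$. A maximal abelian subgroup $A$ of $U$ is
closed and contains the center, so it is normal in $U$. Hence $A=C_U(A)$ is
open, again by Proposition \ref{prop.abelian}.
\end{proof}

\begin{corollary}\label{corollary.central}
Every profinite subgroup $K$ of $\ham$ has an open normal subgroup $W$ with the
following property: if $z\in W$ commutes with all its $K$-conjugates, then $z$
is central in $W$.
\end{corollary}
\begin{proof}
Let $A$ be maximal among the abelian normal subgroups of $K$. It is closed, and
$W=C_K(A)$ is open by Proposition \ref{prop.abelian}. For $z$ as in the
statement, $A$ and the conjugates of $z$ generate an abelian normal subgroup of
$K$. So $z\in A$.
\end{proof}

\section{Profinite subgroups of $\ham$}\label{section.profinite}
\subsection{Proof of Theorem \ref{theorem.main}}
Let $G$ be a profinite subgroup of $\ham$. Call a subgroup of $G$ \emph{bad} if
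it is closed and not virtually abelian. We assume that $G$ is bad and derive a
contradiction in four steps.

\medskip
\emph{Step 1. There are a bad subgroup $H$ and positive numbers
$\delta_1\geq\delta_2\geq\cdots$ such that}
\begin{equation}\label{eq.star}
x_1,\ldots,x_r\in H,\quad\|x_i\|<\delta_r
\quad\Longrightarrow\quad
\gen{x_1,\ldots,x_r}\text{ is virtually abelian.}
\end{equation}

If every bad subgroup contained bad subgroups of arbitrarily small norm, we
would get a chain contradicting Theorem \ref{theorem.chain}. So there are a bad
subgroup $H$ and $\epsilon>0$ such that every closed subgroup of $H$ of norm at
most $\epsilon$ is virtually abelian. Choose decreasing $\delta_r$ with
$2f(r)\delta_r\leq\epsilon$. For $K=\gen{x_1,\ldots,x_r}$ as in
\eqref{eq.star}, Theorem \ref{theorem.NS} and \eqref{eq.commutator} give
$\|K'\|\leq\epsilon$. So $K'$ is virtually abelian, and so is $K$ by Corollary
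\ref{corollary.derived}.

Property \eqref{eq.star} passes to every bad subgroup of $H$.

\medskip
\emph{Step 2. We may assume that $H$ contains no pair of bad subgroups which
commute elementwise.}

It suffices to find a bad subgroup of $H$ with this property. Suppose instead
that every bad subgroup of $H$ contains such a pair. By repeatedly splitting
the second member of the pair, we get an infinite sequence $L_1,L_2,\ldots$ of
pairwise commuting bad subgroups.

Each $L_j$ contains two non-commuting elements of norm less than $\delta_2$,
for otherwise it would have an open abelian subgroup by Lemma
\ref{lemma.baire}(2). So $L_j$ contains a non-abelian virtually abelian group
$Q$. Let $A$ be an abelian normal subgroup of finite index in $Q$, and let $P$
be minimal among the non-abelian subgroups of $Q$ containing $A$. All proper
subgroups of the finite group $P/A$ are abelian, so it is solvable, by the
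theorem of Miller and Moreno \cite{MM}. Thus $P$ is solvable. The last
non-abelian term of its derived series is a non-abelian metabelian group
$P_j\subset L_j$.

The $P_j$ commute with one another, so the closed subgroup that they generate
is metabelian. By Corollary \ref{corollary.derived} it has an abelian normal
subgroup $A_0$ of finite index. Choose non-commuting $x_j,y_j\in P_j$. There
are three distinct indices $i,j,k$ for which the pairs $(x_i,y_i)$,
$(x_j,y_j)$, $(x_k,y_k)$ agree modulo $A_0$. Then $x_ix_j^{-1}$ and
$y_iy_k^{-1}$ lie in $A_0$, and
\[
1=[x_ix_j^{-1},y_iy_k^{-1}]=[x_i,y_i],
\]
a contradiction.

\medskip
Fix $H$ as in Steps 1 and 2, and let $W\subset H$ be given by Corollary
\ref{corollary.central}.

\medskip
\emph{Step 3. If $x_1,\ldots,x_r\in W$ have norm less than $\delta_{r+1}$ and
$K=\gen{x_1,\ldots,x_r}$, then $K'$ is finite.}

Let $x\in K$. For each $y\in H$ with $\|y\|<\delta_{r+1}$, the elements $x,y$
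lie in a virtually abelian group by \eqref{eq.star}. So $x^m$ commutes with
$(x^m)^y$ for some $m\geq1$. For fixed $m$ this is a closed condition on $y$.
By Lemma \ref{lemma.baire}(1) there are therefore $m\geq1$, an element
$g\in H$ and an open normal subgroup $U\subset H$ such that
\[
[x^m,(x^m)^y]=1\qquad\text{for all }y\in gU.
\]
Let $N$ be the closed subgroup generated by the $U$-conjugates of $x^m$. Since
$Ug=gU$, the group $N^g$ is topologically generated by the elements $(x^m)^y$
with $y\in gU$. It is normalized by $U$ and commutes with $x^m$, so it commutes
with $N$. The groups $N$ and $N^g$ are isomorphic, so by Step 2 they are
virtually abelian.

Choose an open normal subgroup $U_1$ of $H$, contained in $U$, with $N\cap U_1$
abelian. Then $N\cap U_1$ is a closed abelian normal subgroup of $U$, and it
contains a positive power $z$ of $x$. By Proposition \ref{prop.abelian} the
centralizer of $z$ is open. So $z$ has finitely many $H$-conjugates, and their
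common centralizer $C$ is an open normal subgroup of $H$. Take $l\geq1$ with
$z^l\in C\cap W$. Then $z^l$ commutes with its $H$-conjugates, so it is central
in $W$.

Thus every element of $K$ has a positive power which is central in $K$. By
\eqref{eq.star} the group $K$ has an open abelian subgroup, and this subgroup
is topologically finitely generated because $K$ is. Hence the center of $K$ has
finite index. By Schur's theorem the commutator subgroup of $K$ is finite.

\medskip
\emph{Step 4. The group $H$ is virtually abelian.}

Let $J$ be as in Theorem \ref{theorem.jordan} and set $e=J!$. In any finite
subgroup of $\ham$ all $e$-th powers commute. Set $r=2J+2$ and
$\delta=\delta_{r+2}$. By Lemma \ref{lemma.baire}(2) there is an open subgroup
$U\subset W$ contained in the closure of $\{w\in W\mid\|w\|<\delta\}$. Let
$W_1\subset U$ be given by Corollary \ref{corollary.central} applied to $U$.
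Let $Z$ be the center of $W_1$, and set
\[
X=\{x\in W_1\mid\|x\|<\delta\},\qquad T=\{[x,y]\mid x,y\in X\}.
\]

Suppose that $K$ is topologically generated by at most $r$ elements of $X$. We
claim that
\begin{equation}\label{eq.central}
t^e\in Z\qquad\text{for all }t\in K'.
\end{equation}
If $w\in W$ and $\|w\|<\delta$, then $t$ and $t^w$ lie in
$\bigl(\gen{K,w}\bigr)'$, which is finite by Step 3. So $t^e$ commutes with
$(t^e)^w$. By continuity this holds for all $w\in U$, and \eqref{eq.central}
follows from the choice of $W_1$.

Next we show that $T$ is countable. By Step 3 and \eqref{eq.central}, the
$e$-th power of an element of $T$ is a torsion element of $Z$. There are only
countably many of these, by Lemma \ref{lemma.baire}(3). By Lemma
\ref{lemma.nss} there is a $\tau$-neighborhood $V$ of the identity containing
no non-trivial element of order dividing $e^2$. If $T$ were uncountable, Lemma
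\ref{lemma.cover} would give distinct elements $t_0,\ldots,t_J\in T$ with the
same $e$-th power, and with $t_i^{-1}t_j\in V$ for all $i,j$.

These elements lie in the finite group $K'$, for some $K$ topologically
generated by $r$ elements of $X$. Let $B$ be an abelian normal subgroup of $K'$
of index at most $J$. Two of the $t_i$ lie in the same coset of $B$. Write them
as $t$ and $ts$, with $1\neq s\in B\cap V$. From $(ts)^e=t^e$ we get
\[
s^{t^{e-1}}\cdots s^{t}\,s=1.
\]
The $e$ factors lie in $B$, so they commute. By \eqref{eq.central} each has
$e$-th power equal to $s^e$. Raising the equation to the power $e$ gives
$s^{e^2}=1$, contrary to the choice of $V$. So $T$ is countable.

The set $X\times X$ is non-meager in $W_1\times W_1$, by Lemma
\ref{lemma.baire}(1). It is covered by the countably many closed sets
$\{(x,y)\mid[x,y]=t\}$, $t\in T$. Hence the commutator map is constant on a set
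$aU_0\times U_0b$, where $U_0$ is an open normal subgroup of $W_1$. For
$x\in aU_0$ and $u\in U_0$ this gives $x^{ub}=x^b$, so $x^u=x$. Thus $U_0$
centralizes $aU_0$, and therefore centralizes itself. So $U_0$ is an open
abelian subgroup of $H$. This contradicts the choice of $H$ and proves the
theorem. \qed

\section{Compact groups, symplectic actions and $p$-adic groups}
\label{section.lie}
We use two standard structure theorems for a compact group $G$, see
\cite[Theorems 9.24 and 9.41]{HM}. First, $G^0$ is the product of its center
and $S=(G^0)'$, and $S$ is the quotient of a product $\prod_{i\in I}S_i$ of
simply connected compact simple Lie groups by a closed central subgroup.
Second, $G=G^0D$ for some closed profinite subgroup $D$.

\subsection{Proof of Theorem \ref{theorem.compact}}
(1) Identify $G$ with its image, and let $S$ be as above. Each $S_i$ contains a
non-central element $g_i$ with $g_i^4=1$, coming from a root subgroup. The
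image of $\prod\langle g_i\rangle$ in $S$ is closed and has finite exponent,
and it is infinite if $I$ is. By Lemma \ref{lemma.baire}(3) the set $I$ is
finite, so $S$ is a connected semisimple Lie group.

Let $C=C_G(S)$. The outer automorphism group of $S$ is finite, so $SC$ is open.
The group $C^0$ is abelian, since it is central in $G^0$. Write $C=C^0D$ with
$D$ profinite. By Theorem \ref{theorem.main} and Proposition
\ref{prop.abelian}, $D$ has an open abelian subgroup $D_0$ which centralizes
$C^0$. Then $A=C^0D_0$ is closed and abelian, and $SA$ is open in $G$.

It remains to prove smoothness. By Lemma \ref{lemma.baire}(2) each simple
factor of $S$ has non-central elements of arbitrarily small norm. Lemma
\ref{lemma.W} and \eqref{eq.commutator} then show that the inclusion of this
factor in $\ham$ is continuous for the Hofer metric. The same follows for $S$.
By Lemma \ref{lemma.bounded}(3) the sets $S\cap\mathcal B_R$ are closed in $S$,
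so one of them has interior. Finitely many of its left translates cover $S$,
and hence $S\subset\mathcal B_{R'}$ for some $R'$. By Lemma
\ref{lemma.bounded}(2) the action $S\times M\to M$ is continuous. A continuous
action of a Lie group by diffeomorphisms is smooth, see \cite[Chapter V]{MZ}.

(2) The group $U(N)$ acts effectively by Hamiltonian diffeomorphisms on
$\mathbb{CP}^N=\mathbb{P}(\mathbb{C}^N\oplus\mathbb{C})$, which gives one
direction. Conversely let $G\subset\ham$, with $S$ and $A$ as in (1). The
abelian group $A$ has at most the cardinality of the continuum, and it contains
no $(\mathbb{Z}/p)^{d+1}$ by Theorem \ref{theorem.jordan}(2). So its divisible
hull embeds in $\mathbb{R}\oplus(\mathbb{Q}/\mathbb{Z})^d$, which is abstractly
isomorphic to the torus $T^d$. Now $SA\simeq(S\times A)/F$ for a finite central
subgroup $F$. Thus $SA$ embeds in the compact Lie group $(S\times T^d)/F$, and
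has a faithful finite dimensional unitary representation. Since $SA$ has finite
index in $G$, the induced representation of $G$ is also faithful, finite
dimensional and unitary. \qed

\subsection{Proof of Theorem \ref{theorem.symp}}
We use the flux homomorphism, see \cite[Chapter 10]{McS}. It maps the identity
component $\Symp_0(M,\omega)$ to a quotient $H^1(M,\mathbb{R})/\Gamma$, its
kernel is $\ham$, and $\Flux(x^g)=g^*\Flux(x)$ for $g\in\symp$.

Let $G\subset\symp$ be the given pro-$p$ group. The group $\symp$ is separable
and locally path connected, so $N=G\cap\Symp_0(M,\omega)$ is a normal subgroup
of countable index in $G$. By Baire's theorem its closure is open. Replacing
$G$ by this closure, which is again topologically finitely generated, we may
assume that $N$ is dense. The Frattini subgroup of $G$ is open, so $G$ is
topologically generated by finitely many elements $x_i\in N$. By Theorem
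\ref{theorem.NS} we have $G'\subset N$.

It follows that the action of $G$ on the lattice $H^1(M,\mathbb{Z})$ factors
through $G/G'$. This is a finitely generated $\mathbb{Z}_p$-module, so all its
subgroups of finite index are open. Hence for every $m\geq1$ the kernel of the
action on $H^1(M,\mathbb{Z})/m$ is open. It contains the dense subgroup $N$, so
it is $G$. Thus $G$ acts trivially on $H^1(M,\mathbb{R})$.

Consequently all the commutators $[g,x_i^{\pm1}]$ have zero flux, and
$G'\subset\ham$ by Theorem \ref{theorem.NS}. By Theorem \ref{theorem.main}
there is an open subgroup $U\subset G$ with $U\cap G'$ abelian. This $U$ is
metabelian. \qed

\begin{remark}\label{remark.sharp}\upshape
Let $G=\mathbb{Z}_p[[t]]\rtimes\mathbb{Z}_p$, where $k\in\mathbb{Z}_p$ acts by
multiplication by $(1+t)^k$. This is a pro-$p$ group with two topological
generators, and it is not virtually nilpotent. We show that it acts effectively
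on $T^2$, preserving area.

The series $(1+t)^k$ are linearly independent, being eigenvectors of
$(1+t)\frac{d}{dt}$ with distinct eigenvalues. So as $k$ runs over a maximal
$\mathbb{Q}$-linearly independent subset of $\mathbb{Z}_p$, they are
algebraically independent over $\mathbb{Q}$. Extend them to a transcendence
basis of the fraction field of $\mathbb{Z}_p[[t]]$. The unit circle contains a
transcendence basis of $\mathbb{C}$, so this field has an embedding in
$\mathbb{C}$ which takes our basis into the unit circle. Every $(1+t)^k$ then
has modulus one, since some positive power of it is a Laurent monomial in the
basis. We get an embedding of $G$ in $\mathbb{C}\rtimes S^1$. The latter group
acts effectively on $S^1\times\mathbb{R}/\mathbb{Z}$ by the area preserving
maps
\[
(c,\zeta)\cdot(z,y)=(\zeta z,\ y+\operatorname{Re}(\bar c\,\zeta z)).
\]
\end{remark}

\subsection{Proof of Theorem \ref{theorem.padic}}
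A $p$-adic Lie group has an open subgroup which is a topologically finitely
generated pro-$p$ group, see \cite[Chapter 8]{DDMS}. So we may assume that $G$
is of this kind. Let $N$ be the kernel of the homomorphism $G\to\symp$.

Suppose that $N\subset\ker\Ad$. The Lie algebra $\mathfrak g$ has trivial
center and $G$ is compact, so $N$ is finite. Then $G/N$ is a topologically
finitely generated pro-$p$ group with Lie algebra $\mathfrak g$, and it embeds
in $\symp$. By Theorem \ref{theorem.symp} the algebra $\mathfrak g$ is
solvable, a contradiction.

So $N$ contains an element $x$ with $\Ad(x)\neq1$. Being normal, $N$ contains
all the products in Lemma \ref{lemma.W}, and hence is open. Finally,
$SO(3,\mathbb{Q}_p)$ has simple Lie algebra and is not discrete, so an open
kernel is non-trivial. \qed

\begin{thebibliography}{99}
\bibitem{AS} M.~S. Atallah and E.~Shelukhin, \emph{Hamiltonian no-torsion},
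arXiv:2008.11758.

\bibitem{BM} S.~Bochner and D.~Montgomery, \emph{Locally compact groups of
differentiable transformations}, Ann. of Math. 47 (1946).

\bibitem{C} S.~U. Chase, \emph{Direct products of modules}, Trans. Amer. Math.
Soc. 97 (1960).

\bibitem{DDMS} J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann and D.~Segal,
\emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{DT} P.~A. Dowerk and A.~Thom, \emph{Bounded normal generation and
invariant automatic continuity}, Adv. Math. 346 (2019).

\bibitem{D} R.~M. Dudley, \emph{Continuity of homomorphisms}, Duke Math. J. 28
(1961).

\bibitem{H} H.~Hofer, \emph{On the topological properties of symplectic maps},
Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{HM} K.~H. Hofmann and S.~A. Morris, \emph{The structure of compact
groups}, 3rd ed., De Gruyter, 2013.

\bibitem{LM} F.~Lalonde and D.~McDuff, \emph{The geometry of symplectic
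energy}, Ann. of Math. 141 (1995).

\bibitem{MSu} L.~N. Mann and J.~C. Su, \emph{Actions of elementary $p$-groups
on manifolds}, Trans. Amer. Math. Soc. 106 (1963).

\bibitem{McS} D.~McDuff and D.~Salamon, \emph{Introduction to symplectic
topology}, 3rd ed., Oxford University Press, 2017.

\bibitem{MM} G.~A. Miller and H.~C. Moreno, \emph{Non-abelian groups in which
every subgroup is abelian}, Trans. Amer. Math. Soc. 4 (1903).

\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological transformation
groups}, Interscience, 1955.

\bibitem{Mu} I.~Mundet i Riera, \emph{Finite subgroups of Ham and Symp}, Math.
Ann. 370 (2018), arXiv:1605.05494.

\bibitem{NS} N.~Nikolov and D.~Segal, \emph{Generators and commutators in
finite groups; abstract quotients of compact groups}, Invent. Math. 190 (2012).

\bibitem{P} L.~Polterovich, \emph{Growth of maps, distortion in groups and
symplectic geometry}, Invent. Math. 150 (2002).

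\bibitem{Papp} L.~Polterovich, \emph{On actions of compact semisimple $p$-adic
Lie groups}, appendix to \cite{S}.

\bibitem{PSS} L.~Polterovich, Y.~Shalom and Z.~Shem-Tov, \emph{Norm rigidity
for arithmetic and profinite groups}, J. Eur. Math. Soc. (2023).

\bibitem{S} E.~Shelukhin, \emph{A symplectic Hilbert--Smith conjecture},
arXiv:2403.07195.

\bibitem{W} B.~L. van der Waerden, \emph{Stetigkeitss\"atze f\"ur halbeinfache
Liesche Gruppen}, Math. Z. 36 (1933).

\bibitem{Z} E.~I. Zelmanov, \emph{On periodic compact groups}, Israel J. Math.
77 (1992).
\end{thebibliography}
\end{document}
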